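\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\TT{\mathcal T}\def\eps{\varepsilon}\def\one{\mathbf 1}

\title{\bf Branching Brownian motion with selection:\\ the logarithmic fluctuations of the edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Brownian bees and the $N$-particle branching Brownian motion, two selection systems whose hydrodynamic limits are free boundary problems. Siboni, Sasorov and Meerson predicted that the radius of the stationary swarm of bees has the anomalous variance $\frac2\pi\frac{\log N}{N}$. We prove this in every dimension, together with a central limit theorem and logarithmic correlations in time. The same result holds for both systems out of equilibrium whenever the free boundary is $C^2$. First, adapting an idea of Deng and Huang, we represent the empirical distribution as the value of an optimal stopping problem for a backward process. This gives the hydrodynamic limit at the optimal rate $N^{-1/2}$. Then we use stopping rules for that process to approximate the edge by a martingale.
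\end{abstract}

\section{Introduction}

Given an integer $N$ and a score function $\psi$ on $\R^d$, a \emph{branching Brownian motion with selection} consists of $N$ particles $X^1,\dots,X^N$ which move as independent Brownian motions with generator $\Delta$ and split in two at rate one. At each splitting, the particle with the largest score is removed. The \emph{edge} of the system is
$$R^N_t:=\max_i\psi(X^i_t).$$
The choice $d=1$, $\psi(x)=x$ gives the $N$-BBM, here travelling to the left. The choice $\psi(x)=|x|$ gives the \emph{Brownian bees}, and the edge is then the radius of the swarm.

Systems of this kind go back to Brunet and Derrida \cite{BD}. De Masi et al.\ \cite{DFPS} obtained the hydrodynamic limit of the $N$-BBM, and the limiting free boundary problem was solved in \cite{BBP}. Berestycki, Brunet, Nolen and Penington \cite{BBNP1,BBNP2} developed the corresponding theory for the bees. They showed in particular that the stationary radius converges to a constant $R_\infty$. More recent work treats the stationary profile of the $N$-BBM \cite{BT}, discontinuous drifts \cite{AMS} and links with inverse first-passage problems \cite{Mercer}. These results are laws of large numbers. The best error bound we know of is $N^{-c}$ for an unspecified $c>0$ \cite{BBNP2}.

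The next question is the size and the law of the error. Using a linearized Langevin equation, cut off by hand at the time scale $1/N$, Siboni, Sasorov and Meerson \cite{SSM} predicted for the stationary bees in dimension one that
\begin{equation}\label{eq:SSM}
\operatorname{Var}(R^N_t)\sim\frac2\pi\,\frac{\log N}{N},
\end{equation}
and that the covariance is logarithmic at short time lags. To our knowledge this has remained unproved. Maillard \cite{Mai} described the fluctuations of the $N$-BBM on the time scale $\log^3N$, where they come from rare excursions of the leading particles. Fluctuations have also been studied for other boundaries, in the Atlas model \cite{DT} and the supercooled Stefan problem \cite{BFH}.

In this paper we prove \eqref{eq:SSM}. Our approach comes from the work of Deng and Huang \cite{DH} on distribution-constrained stopping, which builds on \cite{EJ,COT}. They show that the spatial tail of the paths surviving a stopping rule becomes a submartingale when it is read along a Brownian motion run backward in time. For a barrier rule, this tail is the value of an optimal stopping problem whose obstacle is the prescribed surviving mass. Selection imposes a constraint of the same type, since the surviving mass must equal one. We show that the representation holds for each realization of the particle system, with a randomly perturbed obstacle.

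The main difficulty is that the edge is not a linear statistic. The mass within distance $y$ of the boundary is about $y^2/2$, so an error $N^{-1/2}$ on the distribution function locates the edge only to within $N^{-1/4}$. In fact each dyadic scale between $N^{-1/2}$ and $1$ contributes a displacement of order $N^{-1/2}$. At the smallest scales only a few particles are involved, and linearization fails.

Our first contribution is the pathwise representation, which yields the rate $N^{-1/2}$ both on bounded time intervals and for the stationary bees. Our second contribution is a central limit theorem for the edge, with convergence of all moments. Its proof compares the system with suboptimal stopping rules for the backward process, on a decreasing sequence of scales.

\textbf{Organization of the paper.} Section~\ref{sec:main} introduces the models and states the results. Section~\ref{sec:rep} proves the representation and the rate, and Section~\ref{sec:edge} treats the fluctuations. Two auxiliary estimates are proved in the appendices.

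\subsection{Notations}

We write $\eps:=N^{-1/2}$, and $N$ is always large. The symbol $\|\cdot\|$ denotes the supremum norm in space, $\|\cdot\|_p$ the $L^p(\P)$ norm, and $(f,g):=\int fg\,dy$. The process $B$ is a Brownian motion with generator $\Delta$ started at $0$. Constants $c,C>0$ may change from line to line and never depend on $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-q})$ for every $q$.

For martingales, $\langle\cdot\rangle$ is the predictable bracket. If $M_0=0$ and the jumps of $M$ are bounded by $j$, Freedman's inequality \cite[Appendix B]{SW} states that
\begin{equation}\label{eq:freedman}
\P\big(\exists t:\ |M_t|\ge a,\ \langle M\rangle_t\le v\big)\le2\exp\Big(-\frac{a^2}{2v+2ja}\Big).
\end{equation}

\section{Selection systems and the fluctuations of their edge}\label{sec:main}

\subsection{Formulation of the particle systems and their limits}

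For the $N$-BBM set $I=\R$ and $\beta=0$. For the bees set $I=[0,\infty)$ and $\beta(r)=(d-1)/r$. Between jumps, and in the interior of $I$, the scores are independent diffusions with generator $\partial_r^2+\beta\partial_r$. At the times $T_1<T_2<\cdots$ of a Poisson process of rate $N$, a uniformly chosen particle is duplicated and a particle with score $r_k:=R^N_{T_k-}$ is removed. Define
$$F^N(t,r):=\frac1N\#\{i:\psi(X^i_t)<r\},\qquad A:=\partial_r^2-\beta\partial_r .$$

The limiting problem is
\begin{equation}\label{eq:FBP}
\partial_t\bar F=A\bar F+\bar F-\one_{\{r>R_t\}},\qquad 0\le\bar F\le1,\qquad \bar F=1\ \text{ on }\{r\ge R_t\},
\end{equation}
with $\bar F(0,\cdot)=F_0$, and with $\bar F(t,0)=0$ for the bees. By \cite{BBP,BBNP1}, for every continuous distribution function $F_0$ it has a solution in the following sense: $\bar F$ is continuous, $R$ and $\partial_r\bar F$ are continuous for $t>0$, and the equation holds in distributions.

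For each $N$ the bees have a unique invariant law, to which they converge in total variation from any configuration \cite{BBNP2}. Let $j_{\nu,k}$ be the $k$-th positive zero of the Bessel function $J_\nu$, and put $R_\infty:=j_{d/2-1,1}$. Let $U$ be the probability density on the ball of radius $R_\infty$ which solves $\Delta U+U=0$ and vanishes on the boundary. Then $F^\infty(r):=\int_{|x|<r}U$ is a stationary solution of \eqref{eq:FBP}. It is proportional to $r^{d/2}J_{d/2}(r)$ on $[0,R_\infty]$.

We work in one of two regimes.
\begin{itemize}
\item[(I)] \emph{Either model, out of equilibrium.} The initial positions are i.i.d.\ with a density bounded by $Ce^{-c|x|}$. The function $F_0$ is the distribution function of their score, and $(\bar F,R)$ solves \eqref{eq:FBP}.
\item[(II)] \emph{Stationary bees.} The system has its invariant law at every $t\in\R$, and $(\bar F,R)\equiv(F^\infty,R_\infty)$.
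\end{itemize}

\subsection{Probabilistic characterization of the empirical distribution}

Let $Y$ be the diffusion on $I$ with generator $A$, absorbed at $0$ in the case of the bees. Write $\E^r$ for expectation over $Y$ alone, with $Y_0=r$, and $P_tf(r):=\E^r[f(Y_t)]$. Let $\TT^t$ be the set of stopping times of $Y$ with values in $[0,t]$. Define
$$S_tf(r):=\inf_{\tau\in\TT^t}\E^r\big[e^\tau\one_{\{\tau<t\}}+e^tf(Y_t)\one_{\{\tau=t\}}\big].$$
Suppose that the initial positions are independent, possibly deterministic, and let $F_0:=\E F^N(0,\cdot)$. The \emph{noise field} is
\begin{equation}\label{eq:V}
V(t,r):=F^N(t,r)+\frac1N\sum_{0<T_k\le t}e^{t-T_k}\P^r(Y_{t-T_k}>r_k)-e^tP_tF_0(r).
\end{equation}

\begin{theorem}\label{thm:rep}
For every realization of the particle system, all $0\le t_1\le t$ and all $r\in I$,
$$(F^N-V)(t,r)=\min_{\tau\in\TT^{t-t_1}}\E^r\Big[e^\tau(1-V)(t-\tau,Y_\tau)\one_{\{\tau<t-t_1\}}+e^\tau(F^N-V)(t_1,Y_\tau)\one_{\{\tau=t-t_1\}}\Big].$$
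Moreover, the solution of \eqref{eq:FBP} satisfies $\bar F(t,\cdot)=S_t\bar F(0,\cdot)$.
\end{theorem}

\begin{theorem}\label{thm:rate}
In regime (I) or (II), let $J\subset[0,\infty)$ be a compact interval and $D^*:=\sup_{t\in J}\|F^N(t,\cdot)-\bar F(t,\cdot)\|$. Then $\|D^*\|_p\le C_p\eps$ for every $p<\infty$, and $D^*\le\eps\log N$ w.o.p.
\end{theorem}

The order $\eps$ is optimal. In regime (I) this is seen at $t=0$, and in regime (II) it follows from Corollary~\ref{cor:bulk}.

\begin{remark}[Comparison with \cite{DH}]
In \cite[Theorem 2.4]{DH} the represented function is a probability and the obstacle is deterministic. Here we represent an empirical distribution, and the optimal rule for $Y$ depends on the whole realization of the particles. Subtracting the noise to obtain a pathwise obstacle problem is a device familiar from reflected stochastic heat equations \cite{NP}.
\end{remark}

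\subsection{Fluctuations via martingale arguments}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $J\subset(0,\infty)$ be a compact interval. Assume either regime (II), or regime (I) with $R$ of class $C^2$ on a neighbourhood of $J$. Let $t_1,\dots,t_k\in J$ depend on $N$ in such a way that
$$-\frac{\log|t_i-t_j|}{\log N}\longrightarrow\gamma_{ij}\in[0,\infty].$$
Then the vector
$$\Big(\sqrt{N/\log N}\,\big(R^N_{t_i}-R_{t_i}\big)\Big)_{1\le i\le k}$$
converges in law, with all its moments, to a centred Gaussian vector with covariance $\frac2\pi\min(\gamma_{ij},1)$. In particular, \eqref{eq:SSM} holds for the stationary bees in every dimension.
\end{theorem}

The bulk of the swarm fluctuates on the usual scale. Let $\nu_k:=(j_{d/2,k}/R_\infty)^2>1$. Let $f_k$ be the radial solution of $\Delta f_k=-\nu_kf_k$ on $\R^d$ with $f_k(0)=1$. Together with the constants, these are the radial Neumann eigenfunctions of the ball of radius $R_\infty$.

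\begin{corollary}\label{cor:bulk}
In regime (II), the variables $\sqrt N\big(\frac1N\sum_if_k(X^i_0)-\int f_kU\big)$, $k\ge1$, converge jointly in law to centred Gaussian variables with covariance
$$\frac1{\nu_k+\nu_l-2}\int\Big(2\nabla f_k\cdot\nabla f_l+(f_k-f_k(R_\infty))(f_l-f_l(R_\infty))\Big)U\,dx .$$
\end{corollary}

\textbf{A martingale approximation.} Theorem~\ref{thm:main} follows from a more precise statement.

\begin{theorem}\label{thm:mart}
Under the assumptions of Theorem~\ref{thm:main}, for each $t\in J$ there is a martingale started from $0$, with jumps bounded by $\eps$ and terminal value $M^t$, such that the following hold for every $p<\infty$, uniformly in $t,t'\in J$:
\begin{gather}
\|R^N_t-R_t-M^t\|_p\le C_p\,\eps(\log N)^{1/10},\label{eq:approx}\\
\Big\|\frac{\langle M^t,M^{t'}\rangle}{\eps^2\log N}-\frac2\pi\min\Big(1,-\frac{\log|t-t'|}{\log N}\Big)\Big\|_p\longrightarrow0.\label{eq:bracket}
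\end{gather}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Divide the martingales by $\eps\sqrt{\log N}$. Their jumps then tend to zero uniformly, and their terminal brackets converge by \eqref{eq:bracket}. The martingale central limit theorem \cite[Chapter VIII]{JS} gives convergence in law of the terminal values. By \eqref{eq:bracket} and the Burkholder--Rosenthal inequality, these values are bounded in every $L^p$. We conclude with \eqref{eq:approx}.
\end{proof}

\begin{remark}[On the regularity assumption]
Nothing is assumed in regime (II). In regime (I), the $C^2$ condition holds for the bees started from the density $U$. It also holds for the $N$-BBM started from a travelling wave, such as $|x|e^{x}\one_{\{x<0\}}$, for which $R_t=-2t$. We do not prove it for general initial data; see \cite{CCS} for smoothness results in the equivalent inverse first-passage problem. Theorem~\ref{thm:rate} does not need it. If the particles are standard Brownian motions, the constant $2/\pi$ becomes $1/\pi$.
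\end{remark}

\section{Proof of Theorems~\ref{thm:rep} and~\ref{thm:rate}}\label{sec:rep}

\subsection{Useful lemmas}

The first lemma is a case of Siegmund duality \cite{Sieg}. For the $N$-BBM it is the switching identity of \cite[Lemma 3.1]{DH}.

\begin{lemma}\label{lem:switch}
For all $x$, $u\ge0$ and $r\in I$, we have $\P(\psi(x+B_u)<r)=\P^r(Y_u>\psi(x))$.
\end{lemma}

\begin{proof}
Call the left side $q(u,r)$. It is bounded and solves $\partial_uq=Aq$; for the bees this follows from the divergence theorem, and $q(u,0)=0$. Hence $q(u-s,Y_s)$ is a bounded martingale for $s<u$. Let $s\uparrow u$, and use that $Y_u$ has no atoms in the interior of $I$.
\end{proof}

\begin{lemma}\label{lem:noise}
Let the initial positions be independent. Suppose that, for $t\in[t_1,t_2]$, the average over $i$ of the laws of $\psi(X^i_0+B_t)$ has a density bounded by $C_0$. Then
$$\Big\|\sup_{t_1\le t\le t_2}\|V(t,\cdot)\|\Big\|_p\le C\eps\sqrt p,\qquad1\le p\le\sqrt N,$$
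where $C$ depends only on $C_0$, $t_2$ and $d$.
\end{lemma}

\begin{proof}
Attach an independent branching Brownian motion to each removed particle. The enlarged system is a \emph{free} branching Brownian motion with $N$ ancestors. Let $NH(t,r)$ be its number of particles with score below $r$ at time $t$, and let $\mathcal G$ be generated by the selected system at all times.

By the many-to-one formula and Lemma~\ref{lem:switch}, $\E H(t,r)=e^tP_tF_0(r)$. For the same reason, $\E[H(t,r)\mid\mathcal G]$ is the sum of the first two terms in \eqref{eq:V}. Thus
$$V=\E[H-\E H\mid\mathcal G].$$
By Jensen's inequality it is enough to prove the bound for $H-\E H$. This is Lemma~\ref{lem:chain}.
\end{proof}

\subsection{The representation and the proof in regime (I)}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
Let $Z:=F^N-V$. By \eqref{eq:V},
$$Z(t,r)=\E^r\Big[e^tF_0(Y_t)-\frac1N\sum_{0<T_k\le t}e^{t-T_k}\one_{\{Y_{t-T_k}>r_k\}}\Big].$$
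For $\tau\in\TT^{t-t_1}$, the strong Markov property of $Y$ gives
\begin{equation}\label{eq:sub}
Z(t,r)=\E^r\Big[e^\tau Z(t-\tau,Y_\tau)-\frac1N\sum_{t-\tau<T_k\le t}e^{t-T_k}\one_{\{Y_{t-T_k}>r_k\}}\Big].
\end{equation}
The sum is nonnegative and $Z\le1-V$. So $Z(t,r)$ is at most the payoff of every $\tau$. Now take
$$\tau^*:=(t-t_1)\wedge\min\{t-T_k:\ t_1<T_k\le t,\ Y_{t-T_k}>r_k\}.$$
For this stopping time the sum in \eqref{eq:sub} vanishes. If $\tau^*<t-t_1$, then $t-\tau^*=T_k$ and $Y_{\tau^*}>r_k$ for some $k$. All scores at time $T_k$ are at most $r_k$, so $F^N(t-\tau^*,Y_{\tau^*})=1$. Hence $\tau^*$ gives equality.

For the limit, \eqref{eq:FBP} and the It\^o--Krylov formula show that
$$e^s\bar F(t-s,Y_s)-\int_0^se^v\one_{\{Y_v>R_{t-v}\}}\,dv$$
is a bounded martingale. The same argument applies, with $\tau^*=t\wedge\inf\{s:Y_s\ge R_{t-s}\}$.
\end{proof}

Comparing the payoffs of each $\tau$ in Theorem~\ref{thm:rep} and in $S_{t-t_1}$, we obtain
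\begin{equation}\label{eq:lip}
\|F^N(t,\cdot)-S_{t-t_1}f\|\le(1+e^{t-t_1})\sup_{t_1\le s\le t}\|V(s,\cdot)\|
\end{equation}
for $f=F^N(t_1,\cdot)$. When $t_1=0$ it also holds for $f=F_0$, because $Z(0,\cdot)=F_0$.

In regime (I), the density of $X^1_0+B_t$ is bounded by $Ce^{-c|x|}$ for $t$ in a bounded interval. So Lemma~\ref{lem:noise} applies with $t_1=0$, and $\|D^*\|_p\le C\eps\sqrt p$. Markov's inequality with $p=c\log^2N$ gives the last assertion of Theorem~\ref{thm:rate}.

\subsection{Proof of Theorem~\ref{thm:rate} in regime (II)}

The factor $e^{t-t_1}$ in \eqref{eq:lip} must be compensated by a contraction.

\begin{lemma}\label{lem:contract}
Consider the bees and fix $K,c_0>0$. There is $T\ge1$ such that, for every non-decreasing $f:I\to[0,1]$ with $f(0)=0$ and $f(K)\ge c_0$,
$$\|S_Tf-F^\infty\|\le\tfrac12\|f-F^\infty\|.$$
\end{lemma}

\begin{proof}
Let $\delta:=\|f-F^\infty\|$. Choose $a>1$ with $aR_\infty<j_{d/2,1}$ and set $\gamma:=a^2-1$. Let $\varphi(r):=(ar)^{d/2}J_{d/2}(ar)$ on $[0,R_\infty]$. Extend it to a positive $C^2$ function which is constant for large $r$. The functions $\varphi$, $F^\infty$, $P_1\one_{(0,\infty)}$ and $P_1\one_{(K,\infty)}$ are all comparable to $\min(r^d,1)$; for the last two, use Lemma~\ref{lem:switch}. Moreover,
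$$(A+1)F^\infty=\one_{\{r>R_\infty\}},\qquad(A+1+\gamma)\varphi\le C\one_{\{r>R_\infty\}}.$$

\emph{Upper bound.} Stop at $\tau=T\wedge\inf\{s:Y_s\ge R_\infty\}$. The processes $e^sF^\infty(Y_s)$ and $e^{(1+\gamma)s}\varphi(Y_s)$ are martingales up to $\tau$. Therefore
$$S_Tf-F^\infty\le\delta e^T\P^r(\tau=T,\,Y_T>0)\le C\delta e^T\E^r[\varphi(Y_{T-1});\tau>T-1]\le C\delta e^{-\gamma T}.$$

\emph{Lower bound.} Call $w$ a subsolution if it is bounded, $w\le1$, and $e^sw(t-s,Y_s)$ is a submartingale for each $t$. If also $w(0,\cdot)\le f$, optional stopping gives $S_tf\ge w(t,\cdot)$. Subsolutions can be concatenated in time, provided each starts below the final value of the previous one.

On $[0,1]$ take $w=\max(P_tf,\ F^\infty-\delta e^tP_t\one_{(0,\infty)})$. Then $w(1,\cdot)\ge aF^\infty$ for $a=\max(c_1,1-C\delta)$, where $c_1\in(0,1)$ depends on $K$ and $c_0$, and the letter $a$ is now reused for this coefficient.

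Next fix $C'$ with $C'\varphi\ge F^\infty$. For $a\le a'\le1$, consider
$$a'F^\infty-C'(a'-a)e^{-\gamma t}\varphi .$$
This function starts below $aF^\infty$. Applying $A+1-\partial_t$ to it gives at least $(a'-C''(a'-a))\one_{\{r>R_\infty\}}$, for some $C''\ge1$. So it is a subsolution for $a'=\min(1,a+a/C'')$. After a fixed time it exceeds $\frac{a+a'}2F^\infty$. This step multiplies $1-a$ by at most $1-c_1/(2C'')$. A fixed number of steps gives $S_Tf\ge F^\infty-\delta/2$. We may take that number large enough for the upper bound as well.
\end{proof}

Let $\Phi$ be the Lyapunov function of Lemma~\ref{lem:lyap}. There is $\Phi_0$ such that, for every $T\ge1$,
$$\E[\Phi(X_{t+T})\mid X_t]\le e^{-c}\Phi(X_t)\quad\text{on }\{\Phi(X_t)>\Phi_0\}.$$
There are also $K\ge R_\infty$ and $c_0\le1/4$ such that $\Phi(X_t)\le\Phi_0$ implies $F^N(t,K)\ge c_0$. Take $T$ from Lemma~\ref{lem:contract} and put $d_n:=\|F^N(nT,\cdot)-F^\infty\|$.

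Condition on the configuration at time $nT-1$ and take that time as the origin. The laws of $|x+B_t|$, for $x\in\R^d$ and $t\ge1$, have uniformly bounded densities. So \eqref{eq:lip} and Lemma~\ref{lem:noise} give variables $\xi_n$ with $\|\xi_n\|_p\le C\eps\sqrt p$ and
$$\|F^N(nT+t,\cdot)-S_tF^N(nT,\cdot)\|\le\xi_n,\qquad0\le t\le T.$$

Let $n_0:=\lceil\log^2N\rceil$. W.o.p., $\xi_n\le1/4$ for all $n\in[-2n_0,0]$, and $\Phi(X_{nT})\le\Phi_0$ for some $n\in[-2n_0,-n_0]$. From that index on, $d_{n+1}\le d_n/2+\xi_n\le3/4$. Indeed, $d_{n+1}\le3/4$ implies $F^N((n+1)T,K)\ge c_0$, so Lemma~\ref{lem:contract} keeps applying. Since $S_tF^\infty=F^\infty$ and $S_t$ is $e^t$-Lipschitz, w.o.p.
$$\sup_{0\le t\le T}\|F^N(t,\cdot)-F^\infty\|\le C\Big(2^{-n_0}+\sum_{n\le0}2^n\xi_n\Big).$$
The left side never exceeds one. Both assertions of Theorem~\ref{thm:rate} follow, by stationarity for a general $J$.\qed

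\section{Proofs of the fluctuation results}\label{sec:edge}

\subsection{Testing against stopped heat kernels}

A \emph{frame} is a $C^2$ function $R$ of time with bounded derivatives, which for the bees is bounded away from $0$. In a frame, set
$$y_i(s):=R_s-\psi(X^i_s),\quad\mu_s:=\frac1N\sum_i\delta_{y_i(s)},\quad W(s,y):=\mu_s((-\infty,y]),\quad\ell_s:=R_s-R^N_s.$$
Fix a small $\delta_0\le1$. While $|y_i|\le\delta_0$, the particle $y_i$ diffuses with generator $\partial_y^2+b\,\partial_y$. Here $b(s,y):=\dot R_s-\beta(R_s-y)$ is bounded together with its first derivatives.

Let $\rho\le\delta_0$ and $Q:=[s_0,s_0+\rho^2]\times[-\rho,\rho]$. A \emph{reference profile of accuracy $\kappa$} on $Q$ is a function $\bar W$, of class $C^1$ in $y$, such that
\begin{equation}\label{eq:ref}
\tfrac14y_+^2\le\bar W\le y_+^2,\qquad\big|\partial_s\bar W-\partial_y^2\bar W+b\,\partial_y\bar W-\bar W+\one_{\{y>0\}}\big|\le\kappa/\rho^2 .
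\end{equation}
We write $D:=W-\bar W$.

Take a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$\omega(s,y):=\chi(y/\rho)\exp\Big(-\frac12\int_0^yb(s,x)\,dx\Big).$$
We choose $\delta_0$ so that the exponential lies in $[\frac12,2]$ for $|y|\le\delta_0$.

\begin{lemma}\label{lem:ito}
Let $0\le z\le\rho/8$. Let $k$ be a smooth solution of $\partial_sk+\partial_y^2k=0$ on $\{y\ge-z\}$ with $k(s,-z)=0$, extended by zero. Put $G:=\omega k$ and $\Gamma(s,y):=\int_y^\infty G(s,x)\,dx$. For $s_0\le\sigma\le t\le s_0+\rho^2$,
\begin{equation}\label{eq:ito}
(D_t,G_t)=(D_\sigma,G_\sigma)+M_t+\mathcal E+\int_\sigma^tW(s,-z)\,\partial_yG(s,-z+)\,ds+\int_\sigma^t\!\int_0^{\ell_s}G\,dy\,ds .
\end{equation}
Here $M$ is a martingale with $M_\sigma=0$, which depends linearly on $G$. Its jumps are at most $\eps^2\int|G|\,dy$, and
\begin{equation}\label{eq:qv}
d\langle M\rangle_s=\eps^2\mu_s\big(2G^2+(\Gamma-\Gamma(s,\ell_s))^2\big)\,ds .
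\end{equation}
If $|D|\le\kappa$ on $Q$, then
$$|\mathcal E|\le C\kappa\rho^{-2}\int_\sigma^t\!\int_{-z}^\rho\big(|k|+\rho|\partial_yk|\one_{\{y>\rho/2\}}\big)\,dy\,ds.$$
\end{lemma}

\begin{proof}
We have $(W_s,G_s)=\mu_s(\Gamma)$. The function $\Gamma$ is $C^1$ and piecewise $C^2$ in $y$. When particle $i$ is duplicated, $\mu_s(\Gamma)$ changes by $\eps^2(\Gamma(y_i)-\Gamma(\ell_s))$. It\^o's formula therefore gives \eqref{eq:qv} and the drift
$$\mu_s(\partial_s\Gamma+\partial_y^2\Gamma+b\,\partial_y\Gamma+\Gamma)-\Gamma(s,\ell_s).$$
After integration by parts, this drift equals
$$\int_{-z}^\rho W\big(\partial_sG+\partial_y^2G+\partial_y(bG)+G\big)\,dy+W(s,-z)\,\partial_yG(s,-z+)-\int_{\ell_s}^\infty G\,dy.$$
By \eqref{eq:ref}, the derivative of $(\bar W_s,G_s)$ has the same form, with $\ell_s=0$ and no boundary term, up to $\kappa\rho^{-2}\int|G|$. Subtract the two expressions. The exponential in $\omega$ cancels the term $b\,\partial_yk$, so the bracket multiplying $D$ is at most $C\rho^{-2}(|k|+\rho|\partial_yk|\one_{\{y>\rho/2\}})$.
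\end{proof}

Identity \eqref{eq:ito} is a local form of \eqref{eq:sub}, for the rule that stops the backward process at the level $-z$. When $z=0$ and $k\ge0$, its last two terms are nonnegative. They are the cost of using a suboptimal rule.

We use the kernels
$$p_u(y):=\frac{e^{-y^2/4u}}{\sqrt{4\pi u}},\qquad g_u(x,y):=p_u(y-x)-p_u(y+x),\qquad h_u(y):=\frac yu\,p_u(y).$$
For $x,y>0$ they satisfy
\begin{gather}
g_u(x,y)+\sqrt u\,|\partial_yg_u(x,y)|\le\frac C{\sqrt u}\min\Big(1,\frac x{\sqrt u}\Big)e^{-(x-y)^2/8u},\label{eq:g}\\
\int_0^\infty g_u(x,y)\,du=x\wedge y,\qquad\int_0^\infty\partial_yg_u(x,0)\,du=1.\label{eq:green}
\end{gather}
Given a time $t$, let $v$ be the first point of $\eps^2\Z$ with $v\ge t$. The \emph{point test at $(t,x)$ with level $z$} is the choice
$$k(s,y)=g_{v+\eps^2-s}(x+z,y+z),\qquad0\le x\le\rho/4,\quad x+z\ge\eps .$$
For this choice, $G_t$ is a bump of width $\eps$ around $x$. Only the grid time $v$ enters the definition of its martingale.

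\begin{lemma}\label{lem:point}
Consider a point test, and suppose $\rho\ge2\eps$.
\begin{itemize}
\item[(a)] If $|D|\le\kappa$ on $Q$ and $t-\sigma\ge\theta$, then $|(D_\sigma,G_\sigma)|+|\mathcal E|\le C\kappa(x+z)/\sqrt\theta$.
\item[(b)] The jumps of $M$ are at most $2\eps^2$. If $W(s,y)\le m+C_1y^2$ on $[\sigma,t]\times[0,\rho]$, then
$$\langle M\rangle_t\le C\eps^2\big(m+(x+z)^2\big)\log(\rho/\eps).$$
\end{itemize}
\end{lemma}

\begin{proof}
Write $\tilde x=x+z$ and $u=v+\eps^2-s\in[\eps^2,2\rho^2]$. By \eqref{eq:g},
$$\int G\,dy\le C\min(1,\tilde x/\sqrt u),\qquad\int_{\rho/2}^\infty|\partial_yk|\,dy\le C\tilde xu^{-1}e^{-c\rho^2/u}.$$
These bounds give (a). In (b), integration by parts gives $\int_{y\le\rho}e^{-(x-y)^2/4u}\mu_s(dy)\le C(m+x^2+u)$. So the density in \eqref{eq:qv} is at most
$$C\eps^2\big((m+x^2)/u+\min(1,\tilde x^2/u)\big).$$
It remains to integrate in $u$.
\end{proof}

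\subsection{Localization of the edge}

The next proposition turns closeness of the profiles on a cylinder into a bound on the edge which is \emph{linear} in the error. It plays the role of improvement of flatness for the obstacle problem \cite{Caf}.

\begin{proposition}\label{prop:loc}
There is a constant $C_1$ such that the following holds for large $N$. Suppose that
$$\eps\rho\le\kappa\le\rho^2(\log N)^{-30},\qquad\log(\rho/\eps)\le\lambda\le\log^2N,\qquad\eta:=\lambda^7\kappa/\rho .$$
Let $\bar W$ be a reference profile of accuracy $\kappa$ on $Q$, and start from any configuration at time $s_0$. Outside an event of probability $e^{-\lambda}$, the bound $\sup_Q|D|\le\kappa$ implies
$$|\ell_s|\le\eta,\qquad W(s,y)\le\eta^2+C_1y^2\qquad\text{for }s\in[s_0+\tfrac12\rho^2,s_0+\rho^2],\ y\in[0,\rho].$$
\end{proposition}

\begin{proof}
All times below lie in $[s_0,s_0+\rho^2]$, and we work on the event $\sup_Q|D|\le\kappa$. Put
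$$\theta:=\rho^2/(8\lambda),\qquad m_*:=(\lambda^6\kappa/\rho)^2 .$$
The assumptions imply $\lambda\to\infty$ and $m_*\le\kappa$. For $m\ge m_*$ they also give
\begin{equation}\label{eq:small}
\eps\le\kappa/\rho\le\lambda^{-6}\sqrt m .
\end{equation}
Let $H(m,\sigma)$ be the statement that $W(s,y)\le m+C_1y^2$ for all $s\ge\sigma$ and $y\in[0,\rho]$. With $C_1\ge2$, the statement $H(\kappa,s_0)$ holds.

Fix $m\in[m_*,\kappa]$ and $\sigma$, and let $z:=C_2\sqrt{\lambda m}$ for a large constant $C_2$. We claim that, outside an event of probability $e^{-2\lambda}$, $H(m,\sigma)$ implies
\begin{equation}\label{eq:step}
-z<\ell_s\le2\lambda^{-2}\sqrt m\quad\text{for }s\ge\sigma+\theta,\qquad\text{and}\qquad H(m/2,\sigma+2\theta).
\end{equation}
Apply the claim with $m=2^{-n}\kappa$ and $\sigma=s_0+2n\theta$, as long as $m\ge m_*$. The last such $n$ satisfies $n\le\log_2(\rho/\eps)\le3\lambda/2$. For this $n$ we have $m<2m_*$ and $\sigma+\theta\le s_0+\rho^2/2$. The proposition follows.

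To prove the claim we use at most $Ce^{3\lambda}$ point tests. By \eqref{eq:freedman} and Lemma~\ref{lem:point}(b), we may assume that each of their martingales is bounded by $C\eps\lambda(\sqrt m+x+z')$, where $z'\in\{0,z\}$ is its level. Each test runs for a time at least $\theta$. So Lemma~\ref{lem:point}(a) and \eqref{eq:small} give
\begin{equation}\label{eq:lin}
|(D_{\sigma'},G_{\sigma'})|+|M_t|+|\mathcal E|\le C\lambda^{-5}\sqrt m\,(\sqrt m+x+z'),
\end{equation}
where $\sigma'$ is the starting time of the test.

\emph{Step 1: the upper bound on $\ell$.} Let $t\ge\sigma+\theta$. Use the point test at $x=\lambda^{-2}\sqrt m$ with level $0$, started at $\sigma$. Note that $x\ge\lambda^4\eps$. The last two terms of \eqref{eq:ito} are nonnegative. Hence
$$(W_t,G_t)\ge cx^2-C\lambda^{-5}m\ge c'\lambda^{-4}m.$$
If $\ell_t>2x$, then $H(m,\sigma)$ and \eqref{eq:g} give $(W_t,G_t)\le Cme^{-c\lambda^8}$, a contradiction.

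\emph{Step 2: the lower bound on $\ell$.} Fix $\sigma'\in\sigma+4m\Z_+$ and condition on a configuration at time $\sigma'$ with $W\le m+C_1y^2$ on $[0,\rho]$. Call a particle \emph{outer} if $y_i(\sigma')\le0$ and \emph{inner} otherwise. There are at most $Nm$ outer particles. Embed the system in a free branching Brownian motion, as in Lemma~\ref{lem:noise}. Consider the following events on $[\sigma',\sigma'+8m]$.
\begin{itemize}
\item[(i)] No descendant of an inner particle reaches $-z/2$, and no line of descent of an outer particle has oscillation larger than $z/2$.
\item[(ii)] The outer particles have at most $2Nm$ descendants at the final time.
\item[(iii)] At least $3Nm$ removals occur before time $\sigma'+4m$.
\end{itemize}
The functions $\psi$ and $R$ are Lipschitz. So the many-to-one formula bounds the probability that (i) fails by
$$CNm\,e^{-cz^2/m}+CNe^{-c\rho^2/m}.$$
Events (ii) and (iii) fail with probability at most $Ce^{-cNm}$, by Poisson tail bounds. We have $\lambda^{12}\le Nm\le e^{2\lambda}$ and $\rho^2/m\ge(\log N)^{30}$. For large $C_2$, the total probability of failure is thus below $e^{-5\lambda}$. There are at most $e^{2\lambda}$ values of $\sigma'$.

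Distinct removed particles have disjoint sets of descendants. By (ii) and (iii), some particle removed before time $\sigma'+4m$ therefore descends from an inner one. By (i), all surviving particles are above $-z/2$ at that moment. By (i) again, $\ell_s>-z$ on $[\sigma'+4m,\sigma'+8m]$. Since $4m\le\theta$, this proves the lower bound in \eqref{eq:step}.

\emph{Step 3: improvement of $m$.} Let $t\ge\sigma+2\theta$ and $x\in\eps\Z\cap[0,\rho/4]$. Use the point test with level $z$, started at $\sigma+\theta$. By Step 2, $W(s,-z)=0$, so the boundary term in \eqref{eq:ito} vanishes. By Step 1 and \eqref{eq:green}, the last term is at most
$$2\int_0^{2\lambda^{-2}\sqrt m}(y+z)\,dy\le C\lambda^{-3/2}m .$$
The right side of \eqref{eq:lin} is at most $x^2+C\lambda^{-4}m$. Also $(\bar W_t,G_t)\le C_3(x^2+\eps^2)$. Finally $W(t,x)\le C_3(W_t,G_t)$, because $W$ is non-decreasing in $y$. Here $C_3$ is an absolute constant. We obtain
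$$W(t,x)\le C_3(C_3+1)x^2+C\lambda^{-3/2}m .$$
Take $C_1:=2C_3(C_3+1)+2$. Rounding up to the grid gives $W(t,y)\le m/2+C_1y^2$ on $[0,\rho/5]$, for large $N$. On $[\rho/5,\rho]$ we have directly $W\le\kappa+y^2\le2y^2$. This proves \eqref{eq:step}.
\end{proof}

\subsection{Linearization down to a mesoscopic scale}

Assume now the hypotheses of Theorem~\ref{thm:main} and fix $t\in J$. All estimates will be uniform in $t$. Use the free boundary $R$ as the frame, and set $\bar W(s,y):=1-\bar F(s,R_s-y)$. By \eqref{eq:FBP}, the expression inside the absolute value in \eqref{eq:ref} vanishes. The boundary Schauder estimate shows that $\partial_y^2\bar W$ and $\partial_s\bar W$ are H\"older continuous up to $y=0+$. There $\bar W=\partial_y\bar W=\partial_s\bar W=0$, so $\partial_y^2\bar W=1$. Thus
\begin{equation}\label{eq:parab}
\bar W(s,y)=\tfrac12y_+^2+O(y_+^{5/2}),
\end{equation}
and $\bar W$ is a reference profile of any accuracy when $\delta_0$ is small.

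Let $D^*$ be as in Theorem~\ref{thm:rate}, for a slightly larger interval. Set
$$\eta_1:=\eps(\log N)^{16},\qquad\rho_1:=\eps(\log N)^{100},\qquad\lambda_1:=(\log N)^{1/100},\qquad\delta_1:=\delta_0^2/2 .$$
Apply Proposition~\ref{prop:loc} with $s_0=t-\delta_0^2$, $\rho=\delta_0$, $\kappa=\eps\log N$ and $\lambda=\log^2N$. W.o.p.,
\begin{equation}\label{eq:apriori}
D^*\le\eps\log N,\qquad|\ell_s|\le\eta_1,\qquad W(s,y)\le\eta_1^2+C_1y^2\quad\text{on }[t-\delta_1,t]\times[0,\delta_0].
\end{equation}
From now on, all tests have level $0$, use the weight $\omega$ with $\rho=\delta_0$, and start at time $t-\delta_1$. Write $M^{s,x}$ for the value at time $s$ of the martingale of the point test at $(s,x)$.

\begin{lemma}\label{lem:sandwich}
Let $\zeta:=\eps\lambda_1$. On the event \eqref{eq:apriori}, for $s\in[t-\delta_1/2,t]$ and $x\in[\zeta,\delta_0/4]$,
\begin{equation}\label{eq:sandwich}
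W(s,x-\zeta)-E(x)\le\tfrac12x^2+M^{s,x}\le W(s,x+\zeta)+E(x),
\end{equation}
where $E(x):=C(x^{5/2}+x^2e^{-\lambda_1}+xD^*+\eta_1^2)$. Moreover, w.o.p.,
\begin{equation}\label{eq:profile}
W(s,y)=(1+o(1))\,y^2/2\quad\text{uniformly for }s\in[t-\delta_1/2,t],\ \ \eta_1\log N\le y\le(\log N)^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:green} and \eqref{eq:apriori}, the last two terms of \eqref{eq:ito} are $O(\eta_1^2)$. Lemma~\ref{lem:point}(a) with $\kappa=D^*$ then gives
$$(D_s,G_s)=M^{s,x}+O(xD^*+\eta_1^2).$$
By \eqref{eq:parab}, $(\bar W_s,G_s)=x^2/2+O(x^{5/2}+\eps^2)$. The bump $G_s$ has mass $1+O(x+e^{-\lambda_1})$ on $[x-\zeta,x+\zeta]$. By \eqref{eq:g} and \eqref{eq:apriori}, the rest of the line contributes $O((x^2+\eta_1^2)e^{-\lambda_1})$ to $(W_s,G_s)$. Monotonicity of $W$ now gives \eqref{eq:sandwich}.

By Lemma~\ref{lem:point}(b) and \eqref{eq:freedman}, w.o.p.\ $|M^{s,x}|\le C\eps(x+\eta_1)\log^2N$ for all $s$ and all $x\in\eps\Z$ in the stated ranges. Inserting this in \eqref{eq:sandwich} proves \eqref{eq:profile}.
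\end{proof}

We can now define the martingale of Theorem~\ref{thm:mart}. It is the one given by Lemma~\ref{lem:ito} for
$$G^t(s,y):=\omega(s,y)\,h_{t-s}(y)\one_{\{y>0\}},\qquad t-\delta_1\le s\le t-\rho_1^2,$$
and it is constant outside this time interval. Its terminal value $M^t$ is known at time $t-\rho_1^2$. Its jumps are at most $C\eps^2/\rho_1\le\eps$. Since $h_u(y)\le Cu^{-1}e^{-y^2/8u}$, formula \eqref{eq:qv} shows that
\begin{equation}\label{eq:diag}
\text{on \eqref{eq:apriori}, its bracket has density at most }C\eps^2/(t-s).
\end{equation}
By \eqref{eq:freedman}, $|M^t|\le\eta_1$ w.o.p. On the whole probability space, the bracket is bounded by a power of $N$.

\begin{lemma}\label{lem:meso}
Outside an event of probability $O((\log N)^{-q})$ for every $q$,
$$\big|W(s,y)-\tfrac12(y+M^t)_+^2\big|\le C\eps\rho_1\lambda_1\qquad\text{for }s\in[t-\rho_1^2,t],\ y\le2\rho_1 .$$
\end{lemma}

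\begin{proof}
By Theorem~\ref{thm:rate} and Markov's inequality, we may assume $D^*\le\eps\lambda_1$. We may also assume \eqref{eq:apriori} and $|M^t|\le\eta_1$. Then $E(x)\le C\eps\rho_1\lambda_1$ for $x\le3\rho_1$.

Take $x\in\eps\Z\cap[\zeta,3\rho_1]$ and $s\in[t-\rho_1^2,t]$, with grid time $v$. The difference $M^{s,x}-xM^t$ is the value at time $s$ of the martingale with test function
$$\omega(s',y)\big(g_{v+\eps^2-s'}(x,y)-x\,h_{t-s'}(y)\one_{\{s'\le t-\rho_1^2\}}\big).$$
Put $u=t-s'$. Since $h_u=-2\partial_yp_u$, Taylor's formula bounds this function by $C\rho_1^3u^{-2}e^{-cy^2/u}$ when $u\ge10\rho_1^2$. The density of the bracket is then at most $C\eps^2\rho_1^6u^{-3}$, which integrates to $C\eps^2\rho_1^2$.

For $u<10\rho_1^2$ we treat the two terms separately, using the proof of Lemma~\ref{lem:point}(b) and \eqref{eq:diag}. They contribute at most $C\eps^2\rho_1^2\log(\rho_1/\eps)$. The jumps are $O(\eps^2)$, and there are $O((\rho_1/\eps)^3)$ pairs $(v,x)$. As $\log(\rho_1/\eps)\le\lambda_1$, inequality \eqref{eq:freedman} gives
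$$|M^{s,x}-xM^t|\le C\eps\rho_1\lambda_1$$
for all these $s$ and $x$, outside an event of probability $e^{-\lambda_1}$.

Now \eqref{eq:sandwich} yields $W(s,y)=y^2/2+yM^t+O(\eps\rho_1\lambda_1)$ for $3\zeta\le y\le2\rho_1$. Since $(M^t)^2\le\eta_1^2\le\eps\rho_1$, this is the assertion in that range. For $y<3\zeta$, both $W$ and $(y+M^t)_+^2$ are $O(\eta_1^2)$.
\end{proof}

\subsection{Identification of the edge and of its variance}

\begin{proof}[Proof of Theorem~\ref{thm:mart}]
\emph{Step 1: proof of \eqref{eq:approx}.} Condition on the past at time $s_0=t-\rho_1^2$, on the event $|M^t|\le\eta_1$. Then $s\mapsto R_s+M^t$ is a deterministic frame, with uniform bounds. In this frame, $y_+^2/2$ is a reference profile at scale $\rho_1$ of accuracy $C\rho_1^3$, and hence of accuracy $\kappa:=C\eps\rho_1\lambda_1$.

Lemma~\ref{lem:meso} says that $\sup_Q|D|\le\kappa$ for this frame and this profile. Apply Proposition~\ref{prop:loc} a second time, with $\rho=\rho_1$ and $\lambda=\lambda_1$. It gives
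$$|R^N_t-R_t-M^t|\le C\eps\lambda_1^8\le\eps(\log N)^{1/10}$$
outside an event of probability $O((\log N)^{-q})$ for every $q$.

The left side is at most $2\eta_1$ w.o.p. Its $L^p$ norms are also bounded by powers of $N$. For $M^t$ this follows from the bound on its bracket. For $R^N_t$ it follows from Lemma~\ref{lem:lyap} in regime (II), and from domination by the free system in regime (I). These three bounds together prove \eqref{eq:approx}.

\emph{Step 2: proof of \eqref{eq:bracket}.} It is enough to work on an event of overwhelming probability. Let $t'=t+\tau$ with $\tau\ge0$, and let $u=t-s$. By \eqref{eq:diag} and the Cauchy--Schwarz inequality, the density of $\langle M^t,M^{t'}\rangle$ is at most $C\eps^2(u(u+\tau))^{-1/2}$. So the ranges $u\le\tau\log N$ and $u\ge1/\log N$ contribute $O(\eps^2\log\log N)$.

It remains to consider $\max(\rho_1^2,\tau\log N)\le u\le1/\log N$. Here $u+\tau=(1+o(1))u$ and $\eta_1\log N\ll\sqrt u$. Integrate by parts and rescale $y$ by $\sqrt u$. By \eqref{eq:profile} and the domination in \eqref{eq:apriori}, uniformly in this range,
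$$2\mu_s(G^tG^{t'})=(2+o(1))\int_0^\infty y\,h_u(y)^2\,dy=\frac{1+o(1)}{\pi u}.$$
Let $\Gamma^t$ and $\Gamma^{t'}$ be the corresponding tail integrals. Since $|\ell_s|\le\eta_1$, their values at $\ell_s$ are both
$$(1+o(1))\int_0^\infty h_u\,dy=\frac{1+o(1)}{\sqrt{\pi u}}.$$
By \eqref{eq:apriori}, their $L^2(\mu_s)$ norms are $O(1)=o(u^{-1/2})$. The second term in the polarized form of \eqref{eq:qv} therefore also contributes $(1+o(1))/(\pi u)$.

The density of the bracket is thus $(2+o(1))\eps^2/(\pi u)$. Integrating in $u$, and using $\rho_1^2=N^{-1+o(1)}$, we obtain \eqref{eq:bracket}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bulk}]
Green's formula gives $\int f_kU=f_k(R_\infty)/(1-\nu_k)$. Let $Z^k_t:=\frac1N\sum_if_k(X^i_t)-\int f_kU$. By It\^o's formula,
$$dZ^k_t=-(\nu_k-1)Z^k_t\,dt-\big(f_k(R^N_t)-f_k(R_\infty)\big)\,dt+dM^k_t .$$
The martingales $M^k$ have jumps $O(1/N)$, and
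$$d\langle M^k,M^l\rangle_t=\frac1{N^2}\sum_i\Big(2\nabla f_k\cdot\nabla f_l+(f_k-f_k(R^N_t))(f_l-f_l(R^N_t))\Big)(X^i_t)\,dt.$$
We have $f_k'(R_\infty)=0$ and $f_k''$ is bounded. By Theorem~\ref{thm:main}, $f_k(R^N_t)-f_k(R_\infty)$ is therefore $O(\eps^2\log N)$ in $L^1$. Since $Z^k$ is bounded,
$$Z^k_0=\int_{-\infty}^0e^{(\nu_k-1)s}\,dM^k_s+o(\eps)\qquad\text{in }L^1 .$$
By Theorems~\ref{thm:rate} and~\ref{thm:main}, the brackets of these integrals, multiplied by $N$, converge in $L^1$ to the stated covariances. The martingale central limit theorem concludes the proof.
\end{proof}

\appendix

\section{The empirical process of the free system}

We use chaining with brackets, in the standard form described in \cite{VW}.

\begin{lemma}\label{lem:chain}
Under the assumptions of Lemma~\ref{lem:noise}, for $1\le p\le\sqrt N$,
$$\Big\|\sup_{t_1\le t\le t_2,\ r\in I}|H(t,r)-\E H(t,r)|\Big\|_p\le C\eps\sqrt p .$$
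\end{lemma}

\begin{proof}
Write $NH=\sum_jn_j$, where $n_j(t,r)$ counts the descendants of the $j$-th ancestor. The $n_j$ are independent. They are bounded by the family sizes $\Xi_j$ at time $t_2$, which are geometric variables.

Define the \emph{cells of level $k$} as follows. Divide $[t_1,t_2]$ into $4^k$ equal closed intervals. For each of them, divide $I$ into $2^k$ closed intervals of equal mass for the averaged score law at the left time endpoint.

Say that family $j$ is \emph{active} in a cell if $n_j$ is not constant on it. This requires a branching during the time interval, or a visit of some particle's score to the space interval. During the time interval a score oscillates by $O(2^{-k})$ in mean. The many-to-one formula and the density bound therefore give
$$\frac1N\sum_j\P(j\text{ is active})\le C2^{-k}.$$

Let $U_j$ be a function of family $j$ with $|U_j|\le\Xi_j$. Suppose it vanishes unless $j$ is active in one of two given cells, of levels $k-1$ and $k$. By the Cauchy--Schwarz inequality, $\sum_j\E|U_j|^q\le N\,q!\,C^q2^{-k/2}$ for integers $q\ge1$. Bernstein's inequality then gives
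$$\Big\|\sum_j(U_j-\E U_j)\Big\|_p\le C\big(2^{-k/4}\sqrt{Np}+p\big).$$
The maximum of at most $64^k$ such sums satisfies the same bound with $p+k$ in place of $p$.

Choose a point in each cell. Given $(t,r)$, pick a cell of each level containing it, and pass successively through the chosen points, up to level $k_0=\lceil2\log_2N\rceil$. Each increment of $n_j$ along this chain has the form $U_j$. The starting value at level $0$ is bounded by $C\sqrt{Np}$ in the same way.

On a cell of level $k_0$, the oscillation of $NH$ is at most $\sum_j\Xi_j\one_{\{j\text{ active}\}}$. This sum has mean $O(1)$, and the preceding bound applies to it too. Adding all contributions gives $C(\sqrt{Np}+(p+\log N)\log N)\le C\sqrt{Np}$.
\end{proof}

\section{A Lyapunov function for the bees}

Let $[x]:=(144d^2+|x|^2)^{1/2}$, $\alpha:=1/3$ and $f(x):=e^{-\alpha[x]}$. Let $\mathcal L$ be the generator of the bees, and put $\Phi(x_1,\dots,x_N):=N/\sum_if(x_i)$.

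\begin{lemma}\label{lem:lyap}
For $N\ge16$ we have $\mathcal L\Phi\le-c\Phi+C$, with constants depending only on $d$. Under the invariant law, $\E\Phi\le C$ and $\|R^N\|_p\le C_pN^2$.
\end{lemma}

\begin{proof}
We have $|\nabla f|\le\alpha f$ and $0\le\Delta[x]\le1/12$. Hence $\Delta f\ge-\alpha^2f/4$ everywhere, and $\Delta f\ge\alpha^2f/2$ for $|x|\ge24d$. Put
$$\pi_i:=\frac{f(x_i)}{\sum_jf(x_j)},\qquad\pi_*:=\min_i\pi_i,\qquad w:=\sum_i(\pi_i-\pi_*).$$
The removed particle is one with weight $\pi_*$. Thus
$$\frac{\mathcal L\Phi}\Phi\le-\sum_i\pi_i\frac{\Delta f}f(x_i)+2\alpha^2\sum_i\pi_i^2-\sum_i\frac{\pi_i-\pi_*}{1+\pi_i-\pi_*}.$$
Let $a$ be the fraction of particles with $|x_i|<24d$. Their total weight is at most $a+w$. Also $\sum_i\pi_i^2\le w+1/N$, and the last sum is at least $w/2$. Since $3\alpha^2<1/2$,
$$\mathcal L\Phi\le\alpha^2\big(a+2/N-1/2\big)\Phi .$$
If $a\le1/8$, the right side is at most $-\alpha^2\Phi/4$. If $a>1/8$, then $\Phi\le C$. This proves the first assertion.

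Next let $\tilde f(x):=e^{[x]/(2N)}$ and $\Psi:=\frac1N\sum_i\tilde f(x_i)$. Then $\Delta\tilde f\le\tilde f/(2N)$ and $\min_i\tilde f(x_i)\le\Phi$. Moreover,
$$\Psi-\max_i\tilde f(x_i)\le-\frac1N\big(\Psi-\min_i\tilde f(x_i)\big).$$
It follows that $\mathcal L\Psi\le-\Psi/(2N)+\Phi/N$.

Start all particles at the origin. By localization, the two drift inequalities give $\E\Phi(X_t)+\E\Psi(X_t)\le C$ for all $t$. This bound passes to the invariant law, by convergence in total variation and Fatou's lemma. Finally, $R^N\le2N\log(N\Psi)$.
\end{proof}

\end{document}
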